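\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{P^1(\mathbb{R})}
\newcommand{\D}{\mathcal{D}}
\newcommand{\hn}{\hat{\nu}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title{The $L^q$ Spectrum and Integrability of Furstenberg Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\nu$ be the Furstenberg measure of a finitely supported Zariski-dense measure on $\PSL_2(\R)$ with algebraic entries. We show that for $1<q\le\infty$ the $L^q$ dimension of $\nu$ is the minimum of $1$ and an exponent which records only exact coincidences between images of a point. When the random walk entropy exceeds twice the Lyapunov exponent, we determine exactly the finite $q$ for which $\nu$ has a density in $L^q$. For free generators and $q=2$ the threshold is given by the spectral radius of a $4\times4$ matrix.
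\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper determines how concentrated a Furstenberg measure is when its generators have algebraic entries. We compute its $L^q$ dimensions for all $q>1$, including its Frostman exponent. Above the critical entropy we find exactly which of the spaces $L^q$, $q<\infty$, contain its density. The generators need not be symmetric, free, uniformly hyperbolic or close to the identity.

Let $\mu$ be a finitely supported probability measure on $G=\PSL_2(\R)$. We assume that $\mu$ is \emph{Zariski-dense}, meaning that its support preserves no finite subset of $\PP$ and lies in no compact subgroup. There is then a unique probability measure $\nu$ on $\PP$ with $\mu*\nu=\nu$, called the \emph{Furstenberg measure}. The random walk entropy and the Lyapunov exponent are
\[
h=\lim_{n\to\infty}\frac1n H(\mu^{*n}),\qquad
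\chi=\lim_{n\to\infty}\frac1n\int\log\|g\|\,d\mu^{*n}(g)>0 .
\]

Guivarc'h \cite{Gui} proved that $\nu(I)\le C|I|^c$ for all intervals $I$ and some $C,c>0$. Hochman and Solomyak \cite{HS} proved that $\dim\nu=\min\{1,h/2\chi\}$ under an exponential separation condition, which holds for algebraic entries. In particular $\nu$ is singular if $h<2\chi$. It is also singular for walks generating a discrete group, by recent work of B\'enard \cite{Ben} and of Kosenko and Tiozzo \cite{KT}.

Absolutely continuous examples were first found by B\'ar\'any, Pollicott and Simon \cite{BPS}. Bourgain \cite{Bou} constructed examples with $C^k$ densities from many algebraic generators very near the identity, and his method was developed in \cite{BISG,BQ18,Kog}. Kittle \cite{Kit} proved absolute continuity whenever
\begin{equation}\label{eq:kittle}
\frac h\chi>C\Big(\max\Big\{1,\log\frac{\log M_\mu}{h}\Big\}\Big)^2 .
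\end{equation}
Here $M_\mu$ is the rate of exponential separation, and $C$ depends on the norms of the generators and on a non-degeneracy bound for $\nu$.

Finer information is carried by the $L^q$ dimensions. Shmerkin \cite{Shm} computed these for exponentially separated self-similar measures. Usuki \cite{Usu} studied uniformly hyperbolic, exponentially separated M\"obius systems without exact overlaps. He showed that the direct analogue of Shmerkin's formula can fail because of shared fixed points, and that when it fails the $L^q$ spectrum is eventually linear. The Frostman exponent of $\nu$ is also studied by Rush \cite{Rus}. Explicit self-similar measures with densities in $L^q$ were recently given by Kittle and Kogler \cite{KK}.

\subsection{Main results}

We say that $\mu$ is \emph{algebraic} if the matrices in its support have algebraic entries. We identify $\PP$ with $\R/\Z$ using the angle divided by $\pi$, and write $g'$ for the derivative of $g\in G$ in this coordinate. Logarithms are to base $2$.

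\begin{definition}
Let $\D_t$ be the partition into dyadic intervals of length $2^{-t}$. For a finite measure $\lambda$ put $S_q(\lambda,t)=\sum_{I\in\D_t}\lambda(I)^q$. The \emph{$L^q$ spectrum} and \emph{$L^q$ dimensions} of $\nu$ are
\[
\tau(q)=\lim_{t\to\infty}\frac{-\log S_q(\nu,t)}t,\qquad
\dim_q\nu=\frac{\tau(q)}{q-1},
\]
and its \emph{Frostman exponent} is $\dim_\infty\nu=\lim_{t\to\infty}-t^{-1}\log\max_{I\in\D_t}\nu(I)$.
\end{definition}

The existence of these limits is shown in Section \ref{sec:stop}. We compare them with the following exponents, in which two words are counted together only if they send a point to exactly the same place.

\begin{definition}
For $q\ge1$ let
\[
Z_q(t)=\sup_{n\ge0,\ y\in\PP}\ \sum_{x\in\PP}\mu^{*n}\big(\{g: gy=x,\ |g'(y)|\le2^{-t}\}\big)^q
\]
and $\sigma(q)=\liminf_{t\to\infty}-t^{-1}\log Z_q(t)$. For $q>1$ the \emph{orbit exponent} is $D_q=\sigma(q)/(q-1)$. We let $D_\infty=\lim_{q\to\infty}D_q$.
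\end{definition}

Since $\log Z_q(t)$ is convex in $q$ and $Z_1\le1$, the function $\sigma$ is concave with $\sigma(1)\ge0$. Hence $D_q$ is continuous and non-increasing on $(1,\infty)$.

\begin{theorem}\label{thm:dim}
Let $\mu$ be finitely supported, Zariski-dense and algebraic. Then for all $1<q\le\infty$,
\[
\dim_q\nu=\min\{1,D_q\}.
\]
\end{theorem}

\begin{theorem}\label{thm:main}
Let $\mu$ be finitely supported, Zariski-dense and algebraic, with $h>2\chi$. Let $q_*=\sup\{q>1:D_q\ge1\}$. Then $q_*\in(1,\infty]$, the measure $\nu$ has a density $\varphi$, and for $1<q<\infty$,
\[
\varphi\in L^q\quad\text{if and only if}\quad q<q_* .
\]
For each such $q<q_*$ there is $s>0$ with $\|\varphi(\cdot+r)-\varphi\|_q=O(|r|^s)$.
\end{theorem}

We always have $D_q\le h/2\chi$; see \eqref{eq:renyi}. So, with no assumption on $h$, the measure $\nu$ has a density in $L^q$ if $D_q>1$ and has none if $D_q<1$.

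For algebraic $\mu$, Theorem \ref{thm:main} replaces the right-hand side of \eqref{eq:kittle} by the optimal constant $2$, and then gives the exact integrability of the density. Compared with \cite{Usu}, Theorem \ref{thm:dim} requires neither uniform hyperbolicity nor freeness, and it gives the slope of the linear part of the spectrum.

\begin{remark}
Three questions are not settled here. We use algebraic entries throughout, whereas \cite{HS,Kit,Usu} need only exponential separation. We do not decide absolute continuity when $h=2\chi$. When $D_\infty>1$ we obtain $\varphi\in L^q$ for every finite $q$, but we do not prove that $\varphi$ is bounded.
\end{remark}

The following consequences are proved in Section \ref{sec:examples}. For free generators the criterion can be computed.

\begin{corollary}\label{cor:free}
Let $k\ge2$ and let $a_1,\dots,a_k\in G$ have algebraic entries and freely generate a free group. Let $\mu=\sum p_i\delta_{a_i}$ with all $p_i>0$. For $1<q<\infty$ put
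\[
\Lambda(q)=\lim_{n\to\infty}\Big(\sum_{i_1,\dots,i_n}(p_{i_1}\cdots p_{i_n})^q\,\|a_{i_1}\cdots a_{i_n}\|^{2(q-1)}\Big)^{1/n}.
\]
Then $\nu$ has a density in $L^q$ if $\Lambda(q)<1$, and has none if $\Lambda(q)>1$. For integer $q$, $\Lambda(q)$ is the spectral radius of $\sum_ip_i^q\,a_i^{\otimes2(q-1)}$.
\end{corollary}

\begin{corollary}\label{cor:explicit}
Let $\beta>0$ be an algebraic number with a Galois conjugate of modulus at least $2$. Let $\mu$ be uniform on
\[
\begin{pmatrix}1&\beta\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\\beta&1\end{pmatrix}.
\]
Then $\nu$ has a density in $L^2$ if and only if $\beta^2<2/3$. It has a density lying in $L^q$ for every finite $q$ if and only if $\beta^2<1/2$.
\end{corollary}

For example, $\beta=\sqrt2-1$ gives $q_*=\infty$, and $\beta=\sqrt3-1$ gives $2<q_*<\infty$. The last corollary has no condition on heights.

\begin{corollary}\label{cor:uniform}
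There is an absolute constant $R_0>1$ with the following property. If $\mu=\frac12(\delta_a+\delta_b)$ is Zariski-dense and algebraic and $\|a\|,\|b\|\le R_0$, then $\nu$ has a density lying in $L^q$ for every finite $q$.
\end{corollary}

\subsection{Outline of the proof}

We first stop the random walk so that the restriction of $\nu$ to an interval $I$ becomes a sum of copies of $\nu$, of total weight $O(\nu(CI))$. This replaces self-similarity and needs no uniform hyperbolicity.

If $\tau(q)<\sigma(q)$, then the $L^q$ norm of $\nu$ must come from places where many different words overlap. The next result says that such overlaps reduce the norm. It is deduced from Shmerkin's inverse theorem by linearising the action, as in \cite{HS,Usu}.

\begin{proposition}\label{prop:flat}
Suppose that $\tau$ is differentiable at $q>1$ and that $\tau(q)<\min\{q-1,\,q\dim_\infty\nu\}$. Let $B\subset G$ be compact and let $\gamma>0$. Then there is $\varepsilon>0$ such that the following holds whenever $L$ is a sufficiently large power of $2$. If $\theta$ is a measure on $B$ of mass at most $1$, giving mass at most $2^{-\gamma L}$ to each ball of radius $2^{-L}$, then
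\[
S_q(\theta*\nu,L)\le2^{-(\tau(q)+\varepsilon)L}.
\]
\end{proposition}

This leaves the case $\tau(q)=q\dim_\infty\nu$, which is the linear alternative found by Usuki. Here there are few intervals of nearly maximal mass. We deduce that the words responsible for one such interval almost agree at a point, and hence agree exactly at a nearby point. This gives Theorem \ref{thm:dim}.

Theorem \ref{thm:dim} bounds the $L^q$ norm of $\nu$ at scale $2^{-t}$ only up to a factor $2^{o(t)}$. To remove this factor we use the transfer operator
\[
Tf=\sum_g\mu(g)\,g_*f,\qquad g_*f=(f\circ g^{-1})\,|(g^{-1})'| .
\]

\begin{proposition}\label{prop:gap}
If $h>2\chi$, then there are $n\ge1$, $p\in(1,2)$ and a Fej\'er operator $\Pi$ such that $\|T^n(1-\Pi)\|_{L^p\to L^p}\le1/4$.
\end{proposition}

As in \cite{HS,Kit}, we condition $\mu^{*n}$ on small cells of $G$. We show that a typical conditional measure gives little mass to cosets of unipotent subgroups, and hence has small norm on $\ell^2$ of the group. The method of \cite{Bou,BISG} then shows that it contracts high frequencies. Theorem \ref{thm:main} follows by interpolating between Proposition \ref{prop:gap} and Theorem \ref{thm:dim}. The endpoint $q_*$ is excluded by a reverse H\"older inequality.

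\subsection{Notation}

From now on $\mu$ is as in Theorem \ref{thm:dim} and $\Gamma$ is the group generated by $\supp\mu$. A \emph{word of length $\ell$} is a product of at most $\ell$ elements of $\supp\mu$ and their inverses. We write $g_n=\omega_1\cdots\omega_n$, where the $\omega_i$ are independent with law $\mu$. For a measure $\theta$ on $\Gamma$, $\|\theta\|_\Gamma$ is the norm of convolution by $\theta$ on $\ell^2(\Gamma)$. Unless stated otherwise, $G$ carries a left invariant Riemannian metric.

For an interval $I$, $CI$ is the concentric interval of length $C|I|$, or the whole circle if $C|I|\ge1$. We abbreviate $S_q(t)=S_q(\nu,t)$ and $\alpha=\dim_\infty\nu$. The notation $X\lesssim Y$ means $X=O(Y)$. Implied constants may depend on $\mu$, on $q$ and on fixed compact sets.

\subsection{Organisation of the paper}

Section \ref{sec:pre} collects known results. Section \ref{sec:stop} constructs the stopped walk, Section \ref{sec:flat} proves Proposition \ref{prop:flat}, and Section \ref{sec:dim} proves Theorem \ref{thm:dim}. Section \ref{sec:gap} proves Proposition \ref{prop:gap} and depends only on Section \ref{sec:pre}. Theorem \ref{thm:main} is proved in Section \ref{sec:main} and the corollaries in Section \ref{sec:examples}.

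\section{Prerequisites}\label{sec:pre}

\subsection{Random walks on $G$}

Almost surely $\|g_n\|\to\infty$ and $g_n\nu\to\delta_\xi$, where $\xi$ has law $\nu$ \cite{BQ16}. As $\nu$ has no atoms, $g_n\lambda\to\delta_\xi$ for Lebesgue measure $\lambda$ too.

The closure of $\Gamma$ is not amenable, so convolution by $\mu$ has spectral radius less than $1$ on $L^2(G)$ \cite{DG}. Testing on indicator functions gives $\varrho<1$ such that for every compact $B$, uniformly in $g\in G$,
\begin{equation}\label{eq:escape}
\mu^{*n}(gB)\lesssim\varrho^n .
\end{equation}
If $\Gamma_0<\Gamma$ is solvable, then $\ell^2(\Gamma/\Gamma_0)$ is weakly contained in $\ell^2(\Gamma)$. So for every probability measure $\theta$ on $\Gamma$,
\begin{equation}\label{eq:kesten}
\theta^{*k}(g\Gamma_0)\le\|\theta\|_\Gamma^k .
\end{equation}

Almost surely $\mu^{*n}(g_n)=2^{-hn+o(n)}$ \cite{KV}, and for fixed $y$ we have $|g_n'(y)|=2^{-2\chi n+o(n)}$. Keeping only these typical elements in the definition of $Z_q$ gives
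\begin{equation}\label{eq:renyi}
D_q\le h/2\chi .
\end{equation}

\begin{lemma}\label{lem:shadow}
There is $C$ such that if $|g'(y)|\le r$, then $g\nu([gy-Cr,gy+Cr])\ge1/2$.
\end{lemma}

\begin{proof}
Represent $y,z\in\PP$ by unit vectors $v,w$. Then $|g'(y)|=|gv|^{-2}$, and the sine of the angle between $gv$ and $gw$ is at most $(|gv||gw|)^{-1}$. Since $\nu$ has no atoms, there is $\eta>0$ independent of $g$ such that $|gw|\ge\eta\|g\|\ge\eta|gv|$ for $z$ in a set of $\nu$-measure at least $1/2$. For these $z$ the distance from $gz$ to $gy$ is $O(r/\eta)$.
\end{proof}

\subsection{Heights}

Choose a real number field $\K$ and a finite set $V$ of places, containing the archimedean ones, such that $\Gamma$ lifts to matrices over the ring $\mathcal O_V$ of $V$-integers. This ring is discrete in $\prod_{v\in V}\K_v$. So for $R\ge2$ there are at most $R^{O(1)}$ matrices over $\mathcal O_V$ with norm at most $R$ at every $v\in V$.

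By Zariski density, $\mu$ acts strongly irreducibly on each $\K_v^2$. Let $\chi_v$ be the Lyapunov exponent there. We use the large deviation theorem in the following form \cite[Chapters 13 and 14]{BQ16}.

\begin{lemma}\label{lem:ld}
For every $\eta>0$ there is $c>0$ such that for all large $n$, all $v\in V$ and all $w\in\K_v^2$, with probability at least $1-2^{-cn}$,
\begin{equation}\label{eq:ld}
\|g_n\|_v\le2^{(\chi_v+\eta)n}\quad\text{and}\quad\|g_nw\|_v\ge2^{(\chi_v-\eta)n}\|w\|_v .
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:liouville}
There is $A\ge1$ such that the following hold for all $\ell\ge1$.
\begin{enumerate}
\item A non-trivial word of length $\ell$ is at distance at least $2^{-A\ell}$ from the identity.
\item Let $\delta\le2^{-A\ell}$ and $z\in P^1(\mathbb C)$. The words of length $\ell$ which move $z$ by at most $\delta$ have a common fixed point within $\delta^{1/3}$ of $z$. This point is real if $z$ is real.
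\end{enumerate}
\end{lemma}

\begin{proof}
The entries of a word $u$ of length $\ell$ have logarithmic height $O(\ell)$, so (1) is Liouville's inequality. For (2) let $u\ne1$. Its fixed points are the roots of the non-zero quadratic form $Q_u(w)=\det(w,uw)$. This form has norm at least $2^{-O(\ell)}$, and its value at a unit vector representing $z$ is at most $2^{O(\ell)}\delta$. Factorising $Q_u$, we see that one of its roots is within $2^{O(\ell)}\delta^{1/2}$ of $z$.

The roots of all these forms have bounded degree and logarithmic height $O(\ell)$, so distinct ones are at least $2^{-O(\ell)}$ apart. If $A$ is large, the roots near $z$ therefore coincide. The set of roots is closed under complex conjugation, which gives the last claim.
\end{proof}

\subsection{Two results from additive combinatorics}

The first is part of Shmerkin's inverse theorem \cite[Theorem 2.1]{Shm}. Norms of finitely supported measures are $\ell^q$ norms.

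\begin{theorem}\label{thm:inverse}
Given $q>1$, $\eta>0$ and $D_0$, there are an integer $D\ge D_0$ and $\varepsilon_0>0$ such that the following holds for $m=\ell D$ with $\ell$ large. Let $\lambda,\rho$ be probability measures on $2^{-m}\Z\cap[0,1/2)$ with $\|\lambda*\rho\|_q\ge2^{-\varepsilon_0m}\|\lambda\|_q$. Then there are $E\subset\supp\lambda$ and $r_0,\dots,r_{\ell-1}\in[0,1]$ such that:
\begin{enumerate}
\item $\|\lambda|_E\|_q\ge2^{-\eta m}\|\lambda\|_q$, and the values of $\lambda$ on $E$ differ by a factor of at most $2$;
\item in some translate of the dyadic grid on $\R/\Z$ by a multiple of $2^{-m}$, each interval of length $2^{-sD}$ meeting $E$ contains exactly $2^{r_sD}$ intervals of length $2^{-(s+1)D}$ meeting $E$;
\item $D\cdot\#\{s:r_s\ge1-\eta\}\ge-\frac q{q-1}\log\|\rho\|_q-\eta m$.
\end{enumerate}
\end{theorem}

The second is the $\ell^2$-flattening lemma of Boutonnet, Ioana and Salehi Golsefidy \cite[Lemma 4.1]{BISG}. In it, distances are Hilbert--Schmidt distances in the adjoint representation, $H^{(r)}$ is the $r$-neighbourhood of $H$, and $P_\delta$ is the $L^1$-normalised indicator of the $\delta$-ball about the identity.

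\begin{theorem}\label{thm:bisg}
For every $\kappa>0$ there is $\gamma_0>0$ such that the following holds for all small $\delta>0$. Let $\vartheta$ be a symmetric probability measure on the ball of radius $\delta^{-\gamma_0}$ about the identity. Suppose that $\|\vartheta*P_\delta\|_2\ge\delta^{-1/100}$, and that $\vartheta*\vartheta(H^{(r)})\le\delta^{-\gamma_0}r^\kappa$ for all $r\ge\delta$ and all proper closed connected $H<G$. Then $\|\vartheta*\vartheta*P_\delta\|_2\le\delta^{\gamma_0}\|\vartheta*P_\delta\|_2$.
\end{theorem}

\section{Stopped Random Walk}\label{sec:stop}

In this section we obtain a substitute for self-similarity. For an interval $I$ with $|I|\le1/10$ define the stopping time
\[
N_I=\inf\{n:|g_n^{-1}(3I)|\ge1/2\}.
\]
Let $m_I$ be the law of $g_{N_I}$ on the event $N_I<\infty$. We write $|m_I|$ for its total mass.

\begin{lemma}\label{lem:stop}
There are constants $C_0,K_0$ and a compact set $B\subset G$, independent of $I$, with the following properties.
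\begin{enumerate}
\item $\nu|_I=\sum_gm_I(g)\,(g\nu)|_I$, and $|m_I|\le2\nu(C_0I)$.
\item There are $a_{I,j}\in G$, $j\in\Z$, such that each $a_{I,j}^{-1}$ is $O(1/|I|)$-Lipschitz on $I$, and if $N_I=n$ then $g_n\in a_{I,j}B$ for some $j=O(n)$.
\item $\mathbb P[K_0t<N_I<\infty]\le2^{-3t}$ for all $t\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\xi\in I$ then $|g_n^{-1}(3I)|\to1$, so $N_I<\infty$. On the event $N_I<\infty$ we have $\xi=g_{N_I}\xi'$, where $\xi'$ has law $\nu$ and is independent of $g_{N_I}$. This gives the identity in (1). If $m_I(g)>0$, then by the mean value theorem there is $y$ with $gy\in3I$ and $|g'(y)|\le6|I|$. Lemma \ref{lem:shadow} gives $g\nu(C_0I)\ge1/2$, and so $\nu(C_0I)\ge|m_I|/2$.

Let $J_0=[-1/4,1/4]$ and fix a hyperbolic element $d$ whose fixed points are the endpoints of $J_0$. Choose $a_I\in G$ mapping $J_0$ onto $3I$ with derivative comparable to $|I|$ on $J_0$. Put $a_{I,j}=a_Id^j$. The interval $a_I^{-1}I$ stays a fixed distance from the endpoints of $J_0$, so the derivatives of all powers of $d$ are uniformly bounded on it. This gives the Lipschitz bound.

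Suppose $N_I=n$. The steps are bounded, so $g_n^{-1}(3I)$ has length between $1/2$ and $1-c$ for some fixed $c>0$. It therefore equals $b^{-1}J_0$ for some $b$ in a fixed compact set. Then $a_I^{-1}g_nb^{-1}$ preserves $J_0$, so it lies in the one-parameter group through $d$. Hence $g_n\in a_{I,j}B$ for a suitable compact $B$. Since $\|a_I\|\lesssim\|g_n\|\le2^{O(n)}$, we have $j=O(n)$. This proves (2). Now \eqref{eq:escape} gives $\mathbb P[N_I=n]\lesssim n\varrho^n$, which proves (3).
\end{proof}

Consider any boundedly overlapping family of intervals $J\subset I$ of length $O(2^{-s}|I|)$. Their preimages under $a_{I,j}$ have length $O(2^{-s})$ and bounded overlap. So for every finite measure $\lambda$,
\begin{equation}\label{eq:pull}
\sum_J(a_{I,j}\lambda)(J)^q\lesssim S_q(\lambda,s).
\end{equation}
In particular $\sum_Jg\nu(J)^q\lesssim S_q(s)$ whenever $m_I(g)>0$.

Put $C_1=\max\{30,3C_0\}$ and $\hn(I)=\nu(C_1I)$.

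\begin{corollary}\label{cor:local}
Let $q>1$. If any interval $I$ is cut into $2^s$ equal intervals $J$, then
\begin{equation}\label{eq:local}
\sum_J\hn(J)^q\lesssim S_q(s)\,\hn(I)^q .
\end{equation}
If $\theta$ is a finite measure on a fixed compact subset of $G$, then
\begin{equation}\label{eq:submult}
S_q(\theta*\nu,t+s)\lesssim S_q(\theta*\nu,t)\,S_q(s).
\end{equation}
\end{corollary}

\begin{proof}
The first bound is trivial if $|I|>1/30$ or $2^s\le C_1$. Otherwise $C_1J\subset3I$ for all $J$, and we apply Lemma \ref{lem:stop}(1) and \eqref{eq:pull} to $3I$, together with Minkowski's inequality.

Elements $u$ of a compact set are uniformly bi-Lipschitz. So for $I\in\D_t$, \eqref{eq:local} gives $S_q((u\nu)|_I,t+s)\lesssim S_q(s)\,u\nu(CI)^q$. By Minkowski's inequality the same holds with $\theta*\nu$ in place of $u\nu$. Summing over $I$ gives \eqref{eq:submult}.
\end{proof}

Taking $\theta$ to be the unit mass at the identity shows that the limit $\tau(q)$ exists. The function $\tau$ is concave, with $\tau(1)=0$ and $\tau(q)\le q-1$. Since
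\[
S_q(t)^{1/(q-1)}\le\max_{I\in\D_t}\nu(I)\le S_q(t)^{1/q},
\]
the limit $\alpha$ also exists, $\alpha=\lim_{q\to\infty}\dim_q\nu$, and $\tau(q)\le\alpha q$. We have $\alpha>0$ by \cite{Gui}.

\section{Flattening}\label{sec:flat}

Here we prove Proposition \ref{prop:flat}. Fix $q$ as in its statement and write $\tau=\tau(q)$. We first treat translations, following the multifractal argument of \cite{Shm}.

\begin{lemma}\label{lem:linear}
Given $\gamma,C>0$ there is $\varepsilon>0$ such that the following holds for large $m$ and all $I\in\D_m$. Let $\rho$ be a measure of mass at most $1$ on $[-C2^{-m},C2^{-m}]$, giving mass at most $2^{-\gamma m}$ to each dyadic interval of length $2^{-2m}$. Then
\[
S_q(\rho*\nu|_I,2m)\le2^{-(\tau+\varepsilon)m}\,\hn(I)^q .
\]
\end{lemma}

\begin{proof}
Put $a=\tau'(q)$ and $f=aq-\tau$. By concavity $a\le\tau/(q-1)<1$, and hence $f\le a<1$. Let $\kappa>0$ be small. Choose $\delta\in(0,\min\{1,q-1\})$ with $\tau(q\pm\delta)\ge\tau\pm a\delta-\kappa\delta$, and put $\eta=\kappa\delta$. By \eqref{eq:local} there is $D_0$ such that whenever an interval $J$ is cut into $2^D$ equal parts $J'$, with $D\ge D_0$,
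\begin{equation}\label{eq:step}
\sum_{J'}\hn(J')^p\le2^{-(\tau(p)-\eta)D}\,\hn(J)^p\qquad(p=q,\ q\pm\delta).
\end{equation}
We also take $D_0$ large in terms of $C$. Let $D,\varepsilon_0$ be given by Theorem \ref{thm:inverse}, and let $\varepsilon$ be much smaller than $\varepsilon_0,\eta,\gamma$. The constants in $O(\eta)$ and $O(\kappa)$ below depend only on $q$.

Suppose the conclusion fails. By \eqref{eq:local}, $S_q(\nu|_I,2m)\le2^{-\tau m+o(m)}\hn(I)^q$. Young's inequality then shows that $\rho$ has mass at least $2^{-2\varepsilon m}$, and that $S_q(\nu|_I,2m)\gtrsim2^{-(\tau+\varepsilon)m}\hn(I)^q$.

Rescale $\rho$ and $\nu|_I$ by a common factor comparable to $2^m$ and translate them into $[0,1/2)$. Discretise them at scale $2^{-\ell D}$, where $\ell=\lfloor m/D\rfloor$, and normalise. Theorem \ref{thm:inverse} applies to the resulting measures. In the original coordinate it gives a family $E$ of intervals $J$ such that
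\begin{equation}\label{eq:Elarge}
\sum_{J\in E}\nu(J\cap I)^q\ge2^{-(\tau+O(\eta))m}\,\hn(I)^q ,
\end{equation}
and such that all the numbers $\nu(J\cap I)/\hn(I)$ lie in $[w,2w]$ for some $w$. The normalised $\rho$ has atoms of mass at most $2^{-\gamma m/2}$. So $r_s\ge1-\eta$ for a proportion at least $\gamma/3$ of the indices $s$.

We first bound the size of $E$. By \eqref{eq:Elarge} and \eqref{eq:local},
\[
|E|\,w^q=2^{-(\tau+O(\eta))m},\qquad|E|\,w^{q-\delta}\le2^{-(\tau-a\delta-O(\eta))m}.
\]
Dividing gives $w\ge2^{-(a+O(\kappa))m}$, and so $|E|\le2^{(f+O(\kappa))m}$. Thus the mean of the $r_s$ is at most $f+O(\kappa)$.

Now suppose that we keep only $2^{rD}$ of the parts in \eqref{eq:step}. By H\"older's inequality and the case $p=q+\delta$, their contribution to $\sum\hn(J')^q/\hn(J)^q$ is at most
\[
2^{rD\delta/(q+\delta)}\,2^{-(\tau+a\delta-2\eta)Dq/(q+\delta)}
\le2^{-(\tau+\frac\delta{q+\delta}(f-r)-2\eta)D}.
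\]
Using the case $p=q$ when $r>f$, we may replace $f-r$ by its positive part $(f-r)_+$ in the last bound. Apply this at each level $s\ge1$ of the tree formed by $E$. There are at most $2^D$ intervals $J$ at level $1$, and each has $\hn(J)\le\hn(I)$. Comparing the result with \eqref{eq:Elarge} shows that the mean of $(f-r_s)_+$ is $O(\eta/\delta)=O(\kappa)$.

It follows that the mean of $(r_s-f)_+$ is $O(\kappa)$. But this mean is at least $\gamma(1-\eta-f)/3$. For small $\kappa$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Embed $G$ in $\R^9$ by the adjoint representation, and let $Q_m(u)$ be the dyadic cube of side $2^{-m}$ containing $u$. Put $m_j=2^{-j}L$, and fix $j_0\ge1$ with $9\cdot2^{-j_0}\le\gamma/4$. The cubes of level $m_{j_0}$ with mass less than $2^{-\gamma L/2}$ have total mass $O(2^{-\gamma L/4})$. Their contribution is acceptable, so we discard them.

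Put $\gamma_1=\gamma/3j_0$. For every remaining $u$ there is $j\in[1,j_0]$ with
\[
\theta(Q_{2m_j}(u))\le2^{-\gamma_1L}\,\theta(Q_{m_j}(u)).
\]
Split $\theta$ according to the least such $j$ and the cube $Q_{m_j}(u)$. By Minkowski's inequality and \eqref{eq:submult}, it suffices to prove the following claim. If $\theta$ has mass at most $1$, is supported in one cube of level $m$, and gives mass at most $2^{-\gamma_1m}$ to each cube of level $2m$, then
\begin{equation}\label{eq:window}
S_q(\theta*\nu,2m)\le2^{-(2\tau+\varepsilon_1)m}
\end{equation}
for large $m$, where $\varepsilon_1>0$ does not depend on $m$ or $\theta$.

Fix $u_0\in\supp\theta$. For $I\in\D_m$ with centre $x_I$ put $c_I(u)=u_0^{-1}ux_I-x_I=O(2^{-m})$, and let $\rho_I$ be the image of $\theta$ under $c_I$. For $x\in I$ we have $u_0^{-1}ux=x+c_I(u)+O(2^{-2m})$. The supports of the measures $\theta*\nu|_I$ have bounded overlap, so
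\begin{equation}\label{eq:linearise}
S_q(\theta*\nu,2m)\lesssim\sum_{I\in\D_m}S_q(\rho_I*\nu|_I,2m).
\end{equation}

Let $s=\lfloor\gamma_1m/30\rfloor$. Let $E_I$ be the set of $u$ such that $c_I(u)$ lies in a dyadic interval of length $2^{-2m}$ and $\rho_I$-mass greater than $2^{-s}$. There are at most $2^s$ such intervals.

Suppose that the centres of $I_1,I_2,I_3$ are $2^{-s}$-separated. Then the three values $c_{I_i}(u)$, known to within $2^{-2m}$, determine $u$ to within $O(2^{2s-2m})$. Indeed, if $u,\tilde u$ both have these values, then the quadratic form $\det(w,u^{-1}\tilde uw)$ is $O(2^{-2m})$ at three separated unit vectors, and Lagrange interpolation bounds its coefficients. Hence
\[
\theta(E_{I_1}\cap E_{I_2}\cap E_{I_3})\lesssim2^{3s}\,2^{18s}\,2^{-\gamma_1m}\le2^{-s}.
\]

Let $(w_I)$ be the probability vector proportional to $\hn(I)^q$. By \eqref{eq:local}, the intervals within $2^{-s}$ of any given point have total weight
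\[
\lesssim\frac{S_q(m-s)}{S_q(m)}\max_{J\in\D_s}\hn(J)^q=2^{-(\alpha q-\tau)s+o(m)}.
\]
This is exponentially small in $m$ because $\tau<\alpha q$. Expanding the cube and treating the separated and unseparated triples in turn, we obtain $\varepsilon_2>0$ with
\[
\sum_Iw_I\,\theta(E_I)\le\Big(\int\Big(\sum_Iw_I1_{E_I}\Big)^3d\theta\Big)^{1/3}\le2^{-\varepsilon_2m}.
\]
Apply Lemma \ref{lem:linear} to the part of $\rho_I$ coming from the complement of $E_I$. Apply Young's inequality and \eqref{eq:local} to the rest. For some $\varepsilon_3>0$ this gives
\[
S_q(\rho_I*\nu|_I,2m)\lesssim\hn(I)^q\big(2^{-(\tau+\varepsilon_3)m}+\theta(E_I)S_q(m)\big).
\]
Since $\sum_I\hn(I)^q\lesssim S_q(m)=2^{-\tau m+o(m)}$, substituting into \eqref{eq:linearise} proves \eqref{eq:window}.
\end{proof}

\section{Dimension Formula}\label{sec:dim}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
By stationarity and Lemma \ref{lem:shadow}, for all $n$, $y$ and $I\in\D_t$,
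\[
\nu(CI)\ge\tfrac12\,\mu^{*n}\big(\{g:gy\in I,\ |g'(y)|\le2^{-t}\}\big).
\]
Hence $S_q(t)\gtrsim Z_q(t)$, and so $\tau(q)\le\min\{q-1,\sigma(q)\}$.

Both sides are continuous for $q>1$, and the case $q=\infty$ follows by taking limits. So it suffices to reach a contradiction when $\tau$ is differentiable at $q$ and $\tau=\tau(q)<\min\{q-1,\sigma(q)\}$.

Let $t$ be large. For $I\in\D_t$ let $m_I'$ be the part of $m_I$ coming from the event $N_I\le K_0t$. By Lemma \ref{lem:stop},
\[
|m_I-m_I'|\le2^{-3t},\qquad|m_I'|\le2\hn(I),\qquad m_I'\le\sum_{n\le K_0t}\mu^{*n}.
\]

\emph{Case 1: $\tau<\alpha q$.} Choose $\gamma>0$ with $(q+2)\gamma<\sigma(q)-\tau$. Call $g$ \emph{heavy} for $I$ if $m_I'(g)>2^{-\gamma t}\hn(I)$. There are at most $2^{\gamma t+1}$ heavy elements. Let $H_I$ be their total mass.

A given $g$ satisfies $|g^{-1}(3I)|\ge1/2$ for at most six $I\in\D_t$. If it does so for one, then $\|g\|^2\ge2^t/6$, so $|g'(y)|\le2^{4-t}$ for one of the two coordinate directions $y$. By H\"older's inequality,
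\[
\sum_IH_I^q\lesssim2^{\gamma qt}\,t^q\,Z_q(t-4)\le2^{-(\tau+\gamma)t}.
\]

Divide the other elements of $\supp m_I'$ among the $O(t)$ sets $a_{I,j}B$. Each part of the measure can be written as $2\hn(I)\,a_{I,j}\theta$, where $\theta$ is a measure on $B$ of mass at most $1$ whose atoms have mass at most $2^{-\gamma t}$. The quotient $b^{-1}\tilde b$ of two atoms is a word of length $2K_0t$. By Lemma \ref{lem:liouville}(1) we can choose a power $L$ of $2$, comparable to $t$, such that each ball of radius $2^{-L}$ contains at most one atom. Proposition \ref{prop:flat} and \eqref{eq:pull} now give
\[
S_q(\nu|_I,t+L)\lesssim(2^{-3qt}+H_I^q)\,S_q(L)+t^q\,\hn(I)^q\,2^{-(\tau+\varepsilon)L}.
\]
Summing over $I$ gives $S_q(t+L)\le2^{-\tau(t+L)-\varepsilon't}$ for some fixed $\varepsilon'>0$ and all large $t$. This contradicts the definition of $\tau$.

\emph{Case 2: $\tau=\alpha q$.} Fix a small $\varepsilon>0$ and a large integer $K$, and put $L=Kt$. Choose $J\in\D_{t+L}$ of maximal mass, so that $\nu(J)=2^{-\alpha(t+L)+o(t)}$. Let $x\in J\subset I\in\D_t$. For $g\in\supp m_I'$ the function $\log|(g^{-1})'|$ is $2^{O(t)}$-Lipschitz. So if $K$ is large, $|(g^{-1})'|$ varies by a factor of at most $2$ within distance $2^{-L/6}$ of $x$.

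Consider the identity $\nu(J)=\sum_gm_I(g)\nu(g^{-1}J)$, in which $|g^{-1}J|\lesssim2^{-L}$. The part $m_I-m_I'$ contributes at most $2^{-3t-\alpha L+o(t)}$. The $g\in\supp m_I'$ with $|(g^{-1})'(x)|\le2^{(1-\varepsilon)t}$ contribute at most $2^{-\alpha(t+L+\varepsilon t)+o(t)}$. As $0<\alpha\le1$, both contributions are negligible.

For $J'\in\D_L$ let $w(J')$ be the $m_I'$-mass of the remaining $g$ with $g^{-1}x\in J'$. By H\"older's inequality,
\[
\tfrac12\nu(J)\le\sum_{J'}w(J')\,\nu(CJ')\lesssim\|w\|_\infty^{1/q}\,\|w\|_1^{1-1/q}\,S_q(L)^{1/q}.
\]
We have $\|w\|_1\le2^{-\alpha t+o(t)}$, and in the present case $S_q(L)^{1/q}=2^{-\alpha L+o(t)}$. Therefore $\|w\|_\infty\ge2^{-\alpha t-o(t)}$.

Let $F$ be the set of $g$ counted by the largest $w(J')$, and fix $g_0\in F$. For $g\in F$ the word $g_0g^{-1}$ moves $x$ by at most $\|g_0\|^22^{-L}\le2^{-L/2}$. By Lemma \ref{lem:liouville}(2), these words have a common fixed point $x'\in\PP$ within $2^{-L/6}$ of $x$. Put $y=g_0^{-1}x'$. Then every $g\in F$ satisfies $gy=x'$ and $|g'(y)|\le2^{1-(1-\varepsilon)t}$.

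For some $n\le K_0t$ we have $\mu^{*n}(F)\ge2^{-\alpha t-o(t)}$. Thus $Z_q((1-\varepsilon)t-1)\ge2^{-\tau t-o(t)}$, and so $\sigma(q)\le\tau/(1-\varepsilon)$. For small $\varepsilon$ this is a contradiction.
\end{proof}

\section{Spectral Gap}\label{sec:gap}

In this section we assume $h>2\chi$ and prove Proposition \ref{prop:gap}. We write $B_r$ for the ball of radius $r$ about the identity of $G$. The letter $U$ always denotes a unipotent one-parameter subgroup of $G$, and $o$ is the point of the hyperbolic plane fixed by the rotations.

\subsection{Unipotent cosets}

\begin{lemma}\label{lem:typical}
There are $\gamma>0$ and sets $\mathcal G_n\subset\supp\mu^{*n}$ with $\mu^{*n}(\mathcal G_n)\to1$ such that $\|g\|=2^{\chi n+o(n)}$ on $\mathcal G_n$ and, uniformly in $g_0\in G$ and $U$, for large $n$,
\begin{align}
\mu^{*n}(\mathcal G_n\cap g_0B_1)&\le2^{-2\chi n+o(n)},\label{eq:cell}\\
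\mu^{*n}(\mathcal G_n\cap g_0(U\cap B_1))&\le2^{-(2\chi+\gamma)n}.\label{eq:coset}
\end{align}
\end{lemma}

\begin{proof}
By \cite{HS}, $\nu$ has local dimension $1$ almost everywhere. Let $\xi'$ have law $\nu$ and be independent of $g_n$, so that $x=g_n\xi'$ has law $\nu$. With probability tending to $1$, $r=|g_n'(\xi')|$ equals $2^{-2\chi n+o(n)}$. Every element of $g_nB_2$ maps some point to $x$ with derivative $O(r)$. Lemma \ref{lem:shadow} therefore gives $\mu^{*n}(g_nB_2)\le2\nu([x-Cr,x+Cr])$.

So there are sets $\mathcal T_n$ with $\mu^{*n}(\mathcal T_n)\to1$ on which, uniformly,
\[
\mu^{*n}(g)=2^{-hn+o(n)},\qquad\|g\|=2^{\chi n+o(n)},\qquad\mu^{*n}(gB_2)\le2^{-2\chi n+o(n)}.
\]
Any subset of $\mathcal T_n$ satisfies \eqref{eq:cell}. Moreover, for all $g_0$,
\begin{equation}\label{eq:count}
|\mathcal T_n\cap g_0B_1|\le2^{(h-2\chi)n+o(n)}.
\end{equation}

Let $\eta>0$ be small, let $\varepsilon\in(0,1/2)$ be small in terms of $\eta$, and put $k=\lfloor\varepsilon n\rfloor$. For each non-trivial unipotent word of length $2k$ choose an eigenvector in $\K^2$. This gives a set $Y$ of at most $2^{O(k)}$ vectors. Let $\mathcal G_n$ consist of the elements of $\mathcal T_n\cap\mathcal T_{n-k}\mathcal T_k$ which satisfy the inequalities \eqref{eq:ld} for all $v\in V$ and $w\in Y$. By Lemma \ref{lem:ld} and a union bound, $\mu^{*n}(\mathcal G_n)\to1$.

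Let $E=\mathcal G_n\cap g_0(U\cap B_1)$. Write each $g\in E$ as $g=ab$ with $a\in\mathcal T_{n-k}$ and $b\in\mathcal T_k$. The triangle inequality for the points $o$, $ao$, $g_0o$ is an equality up to $o(n)$. By hyperbolicity, $ao$ is within $o(n)$ of a point of the geodesic $[o,g_0o]$ which does not depend on $g$. If the map $g\mapsto a$ is injective on $E$, then \eqref{eq:count} gives $|E|\le2^{(h-2\chi)(n-k)+o(n)}$.

Otherwise $U$ contains a non-trivial word of length $2k$, so it fixes some $w\in Y$. For $g,\tilde g\in E$, choose signs so that $g^{-1}\tilde g=1+N$, where $N$ has image in $\K w$. Then $gN=\tilde g-g$, and
\[
\|gN\|_v=\|N\|_v\,\|gw\|_v/\|w\|_v .
\]
So \eqref{eq:ld} gives $\|N\|_v\lesssim2^{2\eta n}$ for every $v\in V$. Hence $|E|\le2^{O(\eta n)}$, which is at most $2^{(h-2\chi)n/2}$ if $\eta$ is small.

In both cases \eqref{eq:coset} holds with $\gamma=\varepsilon(h-2\chi)/2$.
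\end{proof}

The next lemma uses the thin triangle argument from proofs of the rapid decay property; see \cite{Jol}.

\begin{lemma}\label{lem:rd}
Let $\theta$ be a probability measure on words of length $\ell\ge2$. If $\theta(gU)\le\eta$ for all $g$ and $U$, then $\|\theta\|_\Gamma\le\ell^{O(1)}\eta^{1/2}$.
\end{lemma}

\begin{proof}
For $v\in V$ let $X_v$ be the hyperbolic space or tree of $\SL_2(\K_v)$, with base point $o_v$. Fix a maximal $1$-separated set in $X=\prod X_v$. For $g\in\Gamma$ and $i\in\Z_{\ge0}^V$, take in each $X_v$ the point of $[o_v,go_v]$ at distance $i_v$ from $o_v$, or the endpoint if the segment is too short. Let $p_i(g)$ be a point of the separated set nearest to the resulting point of $X$. We write $z\sim z'$ if $z,z'$ are within a suitable fixed distance.

Let $g\in\supp\theta$ and $x\in\Gamma$. The triangles with vertices $o_v,go_v,gxo_v$ are uniformly thin. So there are $i,j$ with $i_v+j_v=\lfloor d(o_v,go_v)\rfloor$ for all $v$, such that
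\[
p_i(gx)\sim p_i(g)\quad\text{and}\quad p_j(x)\sim p_j(g^{-1}).
\]
There are $\ell^{O(1)}$ possible pairs $(i,j)$. Fix one. Let $E_{z,z'}$ be the set of $g$ satisfying the condition on $i+j$ and having $p_i(g)=z$ and $p_j(g^{-1})=z'$. For non-negative $f,f'\in\ell^2(\Gamma)$, the contribution of $(i,j)$ to $\sum_{g,x}\theta(g)f(x)f'(gx)$ is at most
\[
\sum_{z,z'}\theta(E_{z,z'})\,\|f1_{p_j\sim z'}\|_2\,\|f'1_{p_i\sim z}\|_2
\lesssim\Big(\sum_{z,z'}\theta(E_{z,z'})^2\Big)^{1/2}\|f\|_2\|f'\|_2 .
\]
The sets $E_{z,z'}$ are disjoint, so it remains to show that $\theta(E_{z,z'})\lesssim\eta$.

Each $g\in E_{z,z'}$ moves $z'$ to within a bounded distance of $z$. So the lifts of these elements lie in $a\Omega a'$, where $a,a'\in\prod_v\SL_2(\K_v)$ and $\Omega$ is a fixed compact set. Cover $\Omega$ by $O(1)$ sets $W$ of small diameter. If three lifts $g,\tilde g,\bar g$ lie in $aWa'$, then $u=g^{-1}\tilde g$, $u'=g^{-1}\bar g$ and $uu'$ have traces close to $2$ at every $v\in V$. As $\mathcal O_V$ is discrete, these traces equal $2$. Thus $u-1$ and $u'-1$ are nilpotent and $\tr((u-1)(u'-1))=0$, which makes them linearly dependent. So $E_{z,z'}$ is covered by $O(1)$ cosets $gU$.
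\end{proof}

\subsection{High frequencies}

Let $\pi(g)f=(f\circ g^{-1})|(g^{-1})'|^{1/2}$ be the unitary action of $G$ on $L^2(\R/\Z)$. For $N$ a power of $2$, let $\Del\relax_N$ be the projection onto the span of the characters $e_m$ with $N\le|m|<2N$. The next lemma is a quantitative form of the restricted spectral gap of \cite{Bou,BISG}, proved in the same way.

\begin{lemma}\label{lem:restricted}
For every $c_0\in(0,1)$ there is $c>0$ such that the following holds for large $n$. Let $\theta$ be a probability measure on words of length $2n$, supported in $B_{2^{-c_0n}}$, with $\|\theta\|_\Gamma\le2^{-c_0n}$. Then the essential norm of $\pi(\theta)$ is at most $2^{-cn}$.
\end{lemma}

\begin{proof}
Let $\vartheta=\check\theta*\theta$, where $\check\theta$ is the image of $\theta$ under inversion. Put $\kappa=c_0/10A$, with $A$ from Lemma \ref{lem:liouville}. Take $\gamma_0$ from Theorem \ref{thm:bisg} and let $j_0=\lceil2/\gamma_0\rceil$. We take $n$ large in terms of these constants, and $N$ large in terms of $n$. Put $\delta=N^{-2}$ and $k_1=\lceil n^{-1}\log\delta^{-1}\rceil$. For $k\le2^{j_0+1}k_1$, the elements of $\supp\vartheta^{*k}$ have norm at most $2^{O(k)}=\delta^{-O(1/n)}$.

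We first claim that
\begin{equation}\label{eq:subgroups}
\vartheta^{*k}(H^{(r)})\le r^\kappa\qquad(k_1\le k\le2^{j_0+1}k_1,\ \ \delta\le r\le\delta^{\gamma_0})
\end{equation}
for every proper closed connected $H<G$. Such a group fixes some $z\in P^1(\mathbb C)$. Let $k_0=\lfloor(16An)^{-1}\log r^{-1}\rfloor\le k$. Fix $g\in\supp\vartheta^{*(k-k_0)}$, and let $E$ be the set of $u\in\supp\vartheta^{*k_0}$ with $gu\in H^{(r)}$. For $u_0,u\in E$, the element $u_0^{-1}u$ is a word of length $8nk_0$ which moves $z$ by at most $\delta^{-O(1/n)}r\le r^{1/2}$. By Lemma \ref{lem:liouville}(2), $E$ lies in one coset of a solvable group. So \eqref{eq:kesten} gives $\vartheta^{*k_0}(E)\le2^{-2c_0nk_0}\le r^\kappa$. Averaging over $g$ proves \eqref{eq:subgroups}.

For $r>\delta^{\gamma_0}$ the non-concentration hypothesis of Theorem \ref{thm:bisg} is trivial. Since $\|P_\delta\|_2\lesssim\delta^{-3/2}$, at most $j_0$ applications of that theorem give $k\le2^{j_0}k_1$ such that $F=\vartheta^{*k}*P_\delta$ satisfies $\|F\|_2\le\delta^{-1/100}$.

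Next let $a_t$ be the diagonal element with entries $e^{\pm t/2}$, where $0<t\le1$. Its derivative is $(\cosh t+\sinh t\cos2\pi x)^{-1}$. So the circle splits into boundedly many intervals on each of which $|a_t''|\gtrsim t$ or $|a_t'''|\gtrsim t$, and the same holds for $a_t^{-1}$. Van der Corput's lemma gives
\[
|\langle\pi(a_t)e_m,e_{m'}\rangle|\lesssim(t|m|)^{-1/3}.
\]
Let $\Omega$ be the set of products $ba_tb'$ with $b,b'$ rotations and $0\le t\le1$. Let $f,f'$ be unit vectors with $f=\Delta_Nf$. Integrating first over $b,b'$ and using Parseval's identity, we get
\[
\int_\Omega|\langle\pi(g)f,f'\rangle|^2\,dg\lesssim N^{-2/3}.
\]
As $f'$ is arbitrary, the same bound holds on every left translate of $\Omega$. The support of $F$ is covered by $N^{O(1/n)}$ such translates. By the Cauchy--Schwarz inequality, $\|\pi(F)f\|_2\le N^{-1/3+1/50+O(1/n)}$.

Also $\|\pi(P_\delta)f-f\|_2\lesssim\delta N=N^{-1}$. Hence $\langle\pi(\vartheta)^kf,f\rangle\le N^{-1/4}$. The operator $\pi(\vartheta)$ is positive semidefinite, so by Jensen's inequality
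\[
\|\pi(\theta)f\|_2^2=\langle\pi(\vartheta)f,f\rangle\le N^{-1/4k}\le2^{-c_1n},\qquad c_1=2^{-j_0}/12 .
\]

Finally, elements $u\in\supp\theta$ and their inverses have derivatives in $[2/3,3/2]$. When one of $|m|,|m'|$ exceeds twice the other, two integrations by parts give $\langle\pi(u)e_m,e_{m'}\rangle=O((|m|+|m'|)^{-2})$. So up to a Hilbert--Schmidt operator, $\pi(\theta)$ is tridiagonal with respect to the projections $\Delta_N$. Its essential norm is therefore at most $3\cdot2^{-c_1n/2}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:gap}}

\begin{proof}
Take $\gamma$ and $\mathcal G_n$ from Lemma \ref{lem:typical}. We may assume $\gamma<1$. Put $c_0=\gamma/12$. The set $\{\|g\|\le R\}$ has Haar measure $O(R^2)$. So, using a maximal separated subset, we can partition $\mathcal G_n$ into at most $2^{(2\chi+3c_0)n+o(n)}$ sets $Q\subset g_QB_{2^{-c_0n}}$, with $g_Q\in Q$. Let $w_Q=\mu^{*n}(Q)$. Discard the sets with $w_Q<2^{-(2\chi+\gamma/2)n}$, whose total mass is $o(1)$.

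For each remaining $Q$ let $\theta_Q$ be the law of $g_Q^{-1}g_n$ given $g_n\in Q$. By \eqref{eq:coset} it gives mass at most $2^{-\gamma n/2}$ to every coset $gU$. By Lemma \ref{lem:rd}, $\|\theta_Q\|_\Gamma\le2^{-c_0n}$, so Lemma \ref{lem:restricted} applies. The operator $T_Qf=\sum_u\theta_Q(u)\,u_*f$ differs from $\pi(\theta_Q)$ by $O(2^{-c_0n})$ in norm. So $T_Q$ has essential norm at most $2^{-cn}$ on $L^2$, for some $c>0$ independent of $n$ and $Q$.

Let $\eta>0$ be small compared with $c$, and put $W_Q=\{y:|g_Q'(y)|\le2^{-(2\chi-\eta)n}\}$. Write $T^n=T_1+T_2$, where
\[
T_1f=\sum_Qw_Q\,(g_Q)_*\big(1_{W_Q}T_Qf\big).
\]
Both $T_1$ and $T_2$ preserve positivity. So $\|T_1\|_{L^1\to L^1}\le1$ and $\|T_2\|_{L^2\to L^2}\le2^{O(n)}$. By Lemma \ref{lem:ld} at the given real place,
\[
\|T_2\|_{L^1\to L^1}\le o(1)+\sup_y\mathbb P\big[|g_n'(y)|\ge2^{-(2\chi-\eta)n-1}\big]=o(1).
\]

Fix $x\in\PP$. If $x\in g_QW_Q$, then every $g\in Q$ has $|(g^{-1})'(x)|\ge2^{(2\chi-\eta)n-1}$ and $\|g\|^2\le2^{2\chi n+o(n)}$. These conditions confine $go$ to the intersection of a horoball at $x$ with a ball about $o$, and this intersection has diameter $O(\eta n)$. So these $g$ lie in $2^{O(\eta n)}$ left translates of $B_1$. By \eqref{eq:cell},
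\[
\sum_Qw_Q\,1_{g_QW_Q}(x)\,|(g_Q^{-1})'(x)|\le2^{O(\eta n)}.
\]
The Cauchy--Schwarz inequality and a change of variables now give
\[
\|T_1f\|_2^2\le2^{O(\eta n)}\sum_Qw_Q\|T_Qf\|_2^2 .
\]
There are finitely many $Q$. So if $\eta$ is small and $\Pi$ is a Fej\'er operator of sufficiently high order, depending on $n$, then $\|T_1(1-\Pi)\|_{L^2\to L^2}\le2^{-cn/2}$.

Apply the Riesz--Thorin theorem between $L^1$ and $L^2$ with parameter $s=8/cn$, so that $1/p=1-s/2$. We obtain
\[
\|T_1(1-\Pi)\|_{L^p\to L^p}\le2\cdot2^{-4},\qquad
\|T_2(1-\Pi)\|_{L^p\to L^p}\le o(1)\cdot2^{O(1/c)}.
\]
For large $n$ the sum is at most $1/4$.
\end{proof}

\section{Proof of main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $n,p,\Pi$ from Proposition \ref{prop:gap}. We pass from the operator bound to regularity in the usual way, as in \cite{BQ18}. The operator $T^n(1-\Pi)$ is bounded on $W^{1,p}$. So for small $s>0$ it has norm at most $1/2$ on the complex interpolation space $H^{s,p}=[L^p,W^{1,p}]_s$. Therefore
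\[
\|T^nf\|_{H^{s,p}}\le\tfrac12\|f\|_{H^{s,p}}+C\|f\|_1 .
\]
The probability densities $T^{nk}1$ are thus bounded in $H^{s,p}$, and they converge weakly to $\nu$. Hence $\nu$ has a density $\varphi\in H^{s,p}$. In particular
\begin{equation}\label{eq:modulus}
\|\varphi(\cdot+r)-\varphi\|_1\lesssim|r|^s .
\end{equation}

Let $\varphi_t$ be the conditional expectation of $\varphi$ on $\D_t$. Then
\begin{equation}\label{eq:norms}
\|\varphi_t\|_q^q=2^{(q-1)t}S_q(t).
\end{equation}
So $\varphi\in L^q$ implies $\dim_q\nu=1$, and hence $D_q\ge1$ by Theorem \ref{thm:dim}. In particular $q_*\ge p>1$.

Suppose $1<q<q_1<q_*$. By Theorem \ref{thm:dim} and \eqref{eq:norms}, $\|\varphi_{t+1}-\varphi_t\|_{q_1}\le2^{o(t)}$. By \eqref{eq:modulus}, $\|\varphi_{t+1}-\varphi_t\|_1\lesssim2^{-st}$. H\"older's inequality shows that $\|\varphi_{t+1}-\varphi_t\|_q$ decays exponentially, so $\varphi\in L^q$. For the same reason $\varphi\in L^{q_1}$. Interpolating this with \eqref{eq:modulus} gives the stated modulus of continuity in $L^q$.

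Conversely, suppose $\varphi\in L^q$ with $1<q<\infty$. Then $S_q(t)\lesssim2^{-(q-1)t}$. Letting the partition in \eqref{eq:local} become arbitrarily fine gives
\[
\Big(\frac1{|I|}\int_I\varphi^q\Big)^{1/q}\lesssim\frac1{|I|}\int_{C_1I}\varphi
\]
for every interval $I$. By cutting $I$ into $\lceil C_1\rceil$ equal pieces we may replace $C_1I$ by $2I$. Gehring's lemma \cite[Chapter V, Proposition 1.1]{Gia} states that a non-negative function satisfying this reverse H\"older inequality lies in $L^{q+\varepsilon}$ for some $\varepsilon>0$. Hence $D_{q+\varepsilon}\ge1$, and so $q<q_*$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Free generators}

\begin{proof}[Proof of Corollary \ref{cor:free}]
A non-abelian free subgroup of $G$ is Zariski-dense, so our theorems apply. For $w=(i_1,\dots,i_n)$ write $p_w$ and $a_w$ for the corresponding products.

Suppose $\Lambda(q)<1$. Since $\|a_w\|\le2^{O(n)}$, there are $s>q-1$ and $c>0$ with $\sum_wp_w^q\|a_w\|^{2s}\lesssim2^{-cn}$. The stabiliser in $\Gamma$ of a point is a solvable subgroup of a free group, so it is cyclic. Hence for given $x,y$ only $O(n)$ of the elements $a_w$ send $y$ to $x$. As $|g'(y)|\le2^{-t}$ implies $\|g\|^2\ge2^t$, we get
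\[
Z_q(t)\lesssim\sup_nn^q\,2^{-cn}\,2^{-st}\lesssim2^{-st}.
\]
So $D_q>1$. By \eqref{eq:renyi} and Theorem \ref{thm:main}, $\nu$ has a density in $L^q$.

Now suppose that $\nu$ has a density $\varphi\in L^q$. By Lemma \ref{lem:shadow}, $g\nu$ gives mass at least $1/2$ to an interval of length $O(\|g\|^{-2})$. So $\|g_*\varphi\|_q^q\gtrsim\|g\|^{2(q-1)}$. By stationarity,
\[
\|\varphi\|_q^q\ge\sum_wp_w^q\|(a_w)_*\varphi\|_q^q\gtrsim\sum_wp_w^q\|a_w\|^{2(q-1)},
\]
and so $\Lambda(q)\le1$.

For integer $q$ let $M=\sum_ip_i^q\,a_i^{\otimes2(q-1)}$. Then $\|M^n\|\le\sum_wp_w^q\|a_w\|^{2(q-1)}$. The same sum, taken with Hilbert--Schmidt norms, is a fixed linear functional of $M^n$. So $\Lambda(q)=\lim\|M^n\|^{1/n}$.
\end{proof}

\subsection{Examples with two generators}

\begin{proof}[Proof of Corollary \ref{cor:explicit}]
Call the two matrices $a$ and $b$. For a complex parameter of modulus at least $2$ they generate a free group, by ping-pong on $\{|z|<1\}$ and $\{|z|>1\}$. Freeness is preserved by Galois conjugation, so Corollary \ref{cor:free} applies. The hypothesis on $\beta$ excludes $\beta^2=2/3$ and $\beta^2=1/2$.

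The map $X\mapsto aXa^T+bXb^T$ preserves the matrices $\left(\begin{smallmatrix}x&y\\y&x\end{smallmatrix}\right)$, and acts on $(x,y)$ by
\[
M=\begin{pmatrix}2+\beta^2&2\beta\\2\beta&2\end{pmatrix}.
\]
Iterating from the identity matrix and taking traces shows that $4\Lambda(2)$ is the largest eigenvalue of $M$. Since $\det(4-M)=4-6\beta^2$ and the other eigenvalue is less than $2$, the sign of $\Lambda(2)-1$ is that of $\beta^2-2/3$.

As $b=a^T$, the number $\|a\|^2=\|b\|^2$ is the largest eigenvalue of $ab$, a matrix of trace $2+\beta^2$. If $\beta^2<1/2$, then $\|a\|^2<2$, and $\Lambda(q)\le(\|a\|^2/2)^{q-1}<1$ for all $q>1$. If $\beta^2>1/2$, then $\|a\|^2>2$. The words $(ab)^k$ then give $\Lambda(q)\ge2^{-q}\|a\|^{2(q-1)}$, which exceeds $1$ for large $q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:uniform}]
The measure $\mu'=\frac12(\mu+\delta_1)$ has the same Furstenberg measure as $\mu$. There is an absolute constant $\varrho_0<1$ such that $\|\mu'\|_\Gamma\le\varrho_0$ whenever $a,b$ generate a group which is not virtually solvable. This is deduced from Breuillard's strong Tits alternative \cite{Bre} in \cite[Section 9.2]{Kit}. Choose $R_0>1$ with $\varrho_0R_0^2<1$.

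If $g\in\supp(\mu')^{*n}$ and $|g'(y)|\le2^{-t}$, then $n\ge t/(2\log R_0)$. Each non-empty set $\{g\in\Gamma:gy=x\}$ is a coset of a solvable group, so by \eqref{eq:kesten} its $(\mu')^{*n}$-mass is at most $\varrho_0^n$. The orbit exponents of $\mu'$ therefore satisfy
\[
D_q\ge\frac{\log\varrho_0^{-1}}{2\log R_0}>1
\]
for every $q>1$. The result follows from \eqref{eq:renyi} and Theorem \ref{thm:main}.
\end{proof}

\end{document}
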